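\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\V}{\overline V}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[The limit shape of an anisotropic shrinking flow]{The limit shape of an anisotropic shrinking flow and the logarithmic Minkowski problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider origin-symmetric convex bodies in $\R^{n+1}$ shrinking by anisotropic Gauss curvature, where the anisotropy is an arbitrary even measure $\mu$ on $S^n$ which is not concentrated on a great subsphere. The logarithmic Minkowski problem for $\mu$ need not have a solution. We prove that the flow is well posed, and we find its limit shape for every such $\mu$. The widths of the body decay like powers of the remaining time, and the exponents are the slopes of the Harder--Narasimhan flag of $\mu$. Up to linear maps the body converges to a limit independent of the initial data, namely the product of the solutions of the logarithmic Minkowski problems for the stable factors of $\mu$. We give a necessary and sufficient condition for convergence after rescaling by these powers alone. In particular, the volume-normalised flow converges if and only if $\mu$ satisfies the subspace concentration condition. The solutions of the even $L_p$ Minkowski problem have the same limit shape as $p\to0^+$.
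\end{abstract}

\maketitle

\baselineskip16pt
\parskip3pt

\section{Introduction}

Let $\Omega_0$ be a convex body in $\R^{n+1}$, $n\ge1$, and put $N=n+1$. If $\partial\Omega_0$ is smooth and uniformly convex and $f$ is a smooth positive function on $S^n$, the anisotropic Gauss curvature flow deforms $\Omega_0$ by
\begin{equation}\label{classical}
\frac{\partial X}{\partial t}=-f(\nu)\,\mathcal K\,\nu ,
\end{equation}
where $\mathcal K$ is the Gauss curvature and $\nu$ the outer unit normal. In terms of the support function $u(\cdot,t)$ and the surface area measure $S_{\Omega_t}$ of the evolving body, this reads
\begin{equation}\label{flow}
-\partial_tu\,dS_{\Omega_t}=d\mu ,
\end{equation}
with $d\mu=f\,dx$. We study \eqref{flow} when $\mu$ is an arbitrary Borel probability measure on $S^n$. The volume is then $|\Omega_t|=T-t$, where $T=|\Omega_0|$.

The flow goes back to Firey \cite{Fir74}, who asked for the final shape of a stone worn by collisions. In this model $\mu$ is the distribution of the directions of impact. For constant $f$, Firey showed that symmetric stones become round, and the symmetry was removed by Andrews \cite{And99} for $n=2$, and by Guan--Ni \cite{GN17} and Brendle--Choi--Daskalopoulos \cite{BCD17} in all dimensions. For smooth $f$ see \cite{Gage93,And00,BG25}. When $\mu$ has finite support, \eqref{flow} is a crystalline flow, in which each facet moves with speed inversely proportional to its area; see \cite{Sta98,And02} for polygons and \cite{UY05} for polyhedra.

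A body $K$ with support function $h_K>0$ shrinks homothetically to the origin under \eqref{flow} exactly when $\mu$ is its normalised cone-volume measure
\[
d\V_K=\frac{h_K\,dS_K}{N|K|}.
\]
Finding such a body is the logarithmic Minkowski problem, the case $p=0$ of the $L_p$ Minkowski problem. Sheng and Yi \cite{SY} solved the smooth even $L_p$ Minkowski problem for $p>-n-1$ by means of the flows $\partial_tu=-fu^\alpha\sigma_n^{-\beta}$, and for $p=0$ their flow is \eqref{classical}. Bryan, Ivaki and Scheuer \cite{BIS19} had used expanding flows for the same purpose. Uniqueness for $p=0$ follows from the recent proof of the logarithmic Brunn--Minkowski inequality \cite{OAI26} and of its equality cases \cite{LSX26}. This determines the limit shape for symmetric bodies and smooth even $f$.

The logarithmic Minkowski problem is posed for measures, however, and there it has an obstruction which smooth data never meet. Let $m$ be an even probability measure on the unit sphere of a $d$-dimensional Euclidean space, and write $m(E)$ for the mass of the unit sphere of a subspace $E$. We call $m$ \emph{semistable} if $m(E)\le\dim E/d$ for all $E$, and \emph{stable} if the inequality is strict for $0<\dim E<d$. We call $m$ \emph{polystable} if it is semistable and every $E$ with equality has a complementary subspace $E'$ such that $m(E)+m(E')=1$. This is the subspace concentration condition. B\"or\"oczky, Lutwak, Yang and Zhang \cite{BLYZ13} proved that it characterises the normalised cone-volume measures of symmetric bodies. For all other even measures no symmetric body shrinks homothetically. Andrews \cite{And02} showed that polygons can then degenerate. To our knowledge the behaviour of the flow in this situation was unknown for $n\ge2$. Our purpose is to determine the limit shape for every even measure and in every dimension.

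We first say what a solution is. A \emph{weak solution} of \eqref{flow} is a function $v:\operatorname{int}\Omega_0\to[0,T]$ such that $v^{1/N}$ is concave and
\begin{equation}\label{weak}
\int_{\Omega_0}g\Big(-\frac{Dv}{|Dv|},v\Big)\,dX=\int_0^T\!\!\int_{S^n}g(x,t)\,d\mu(x)\,dt
\end{equation}
for all continuous $g$. We set $\Omega_t=\overline{\{v>t\}}$, so that $v$ is the arrival time. This transport form of the flow was used by Bogachev and Kolesnikov \cite{BK09} for absolutely continuous measures.

\begin{theorem}\label{main1}
For every Borel probability measure $\mu$ on $S^n$ and every convex body $\Omega_0$ there is a unique weak solution. It is the classical solution when the data are as in \eqref{classical}, and it satisfies \eqref{flow} for every $t\in(0,T)$, with $\partial_t$ the right derivative. If $\mu_j\to\mu$ weakly and $\Omega^j_0\to\Omega_0$ in the Hausdorff metric, then $\Omega^j_t\to\Omega_t$ for every $t<T$.
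\end{theorem}

For the rest of this section \emph{$\mu$ is even and is not concentrated on a great subsphere}. Put $E_0=\{0\}$. As long as $E_{i-1}\ne\R^N$, let
\[
\lambda_i=\max_{E\supsetneq E_{i-1}}\frac{\mu(E)-\mu(E_{i-1})}{\dim E-\dim E_{i-1}},
\]
and let $E_i$ be the largest subspace attaining the maximum. This gives the \emph{Harder--Narasimhan flag} $E_0\subset E_1\subset\dots\subset E_r=\R^N$, with slopes $\lambda_1>\dots>\lambda_r>0$ (Lemma \ref{HN}). We write
\begin{gather*}
F_i=E_i\cap E_{i-1}^\perp,\qquad d_i=\dim F_i,\qquad \Sigma_i=S^n\cap E_i\setminus E_{i-1},\\
\mu^*=\sum_{i=1}^r\frac1{N\lambda_i}\,\mu|_{\Sigma_i}.
\end{gather*}
Then $\mu^*$ is a semistable probability measure. If $\mu$ itself is semistable, then $r=1$, $\lambda_1=1/N$ and $\mu^*=\mu$.

For subspaces $H\subset H'$ and a measure $m$ with $m(H')>m(H)$, define $m_{H'/H}$ as follows. Restrict $m$ to $H'\setminus H$, project orthogonally to $H'\cap H^\perp$ and then radially to the unit sphere, and normalise the mass to one. We put $\mu_i=\mu_{E_i/E_{i-1}}$. Next refine the flag to a maximal chain $\{0\}=H_0\subset\dots\subset H_k=\R^N$ of subspaces with $\mu^*(H_l)=\dim H_l/N$. The measures $m_l=\mu_{H_l/H_{l-1}}$ are stable. Hence there is a symmetric body $Q_l$ in $W_l=H_l\cap H_{l-1}^\perp$, unique up to dilation, with $\V_{Q_l}=m_l$. We set
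\[
Q_\mu=Q_1\times\dots\times Q_k .
\]
Our main result is the following.

\begin{theorem}\label{main2}
Let $\Omega_0$ be any origin-symmetric convex body. Then $\Omega_t$ shrinks to the origin, and as $t\to T$ the following hold.
\begin{itemize}
\item[(i)] For every $x\in\Sigma_i$ we have $u(x,t)=(T-t)^{\lambda_i+o(1)}$.
\item[(ii)] The measures $\V_{\Omega_t}$ converge to $\mu^*$ in total variation.
\item[(iii)] There are $A_t\in GL(N)$ such that $A_t\Omega_t\to Q_\mu$ in the Hausdorff metric.
\end{itemize}
\end{theorem}

Thus the exponents and the affine limit shape depend on $\mu$ alone. It also follows that $Q_\mu$ is independent of the chain $(H_l)$, up to linear maps. The next theorem tells exactly when the error $o(1)$ in (i) can be removed. Let $\Lambda_t$ be the linear map which acts on $F_i$ as multiplication by $(T-t)^{-\lambda_i}$.

\begin{theorem}\label{main3}
Let $\Omega_0$ be any origin-symmetric convex body. The following are equivalent.
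\begin{itemize}
\item[(a)] $\Lambda_t\Omega_t$ converges to a convex body as $t\to T$.
\item[(b)] $\Lambda_t\Omega_t$ stays bounded as $t\to T$.
\item[(c)] Every $\mu_i$ is polystable, and
\begin{equation}\label{logmoment}
\int_{\Sigma_i}\big|\log\dist(x,E_{i-1})\big|\,d\mu(x)<\infty\qquad(1\le i\le r).
\end{equation}
\end{itemize}
In this case the limit is a product $L_1\times\dots\times L_r$, where $L_i\subset F_i$ and $\V_{L_i}=\mu_i$.
\end{theorem}

\begin{cor}\label{cor}
Let $\Omega_0$ be origin-symmetric. The normalised bodies $(T-t)^{-1/N}\Omega_t$ converge if and only if $\mu$ satisfies the subspace concentration condition. The limit then solves the logarithmic Minkowski problem for $\mu$.
\end{cor}

The same objects govern the $L_p$ Minkowski problem near $p=0$. For $0<p<1$ there is an origin-symmetric body $K_p$ such that $h_{K_p}^{1-p}dS_{K_p}$ is a multiple of $\mu$ \cite{HLYZ10}. We dilate it so that $\int h_{K_p}^p\,d\mu=1$.

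\begin{theorem}\label{main4}
As $p\to0^+$, we have $h_{K_p}(x)^p\to(N\lambda_i)^{-1}$ for every $x\in\Sigma_i$, and $\V_{K_p}\to\mu^*$ in total variation. Moreover $A_pK_p\to Q_\mu$ for suitable $A_p\in GL(N)$.
\end{theorem}

The proofs combine two functionals,
\begin{equation}\label{functionals}
\mathcal H=\int_{S^n}\log\frac{d\mu}{d\V_{\Omega_t}}\,d\mu,\qquad
\mathcal J=\int_{S^n}\log u\,d\mu^*-\frac1N\log|\Omega_t| .
\end{equation}
The first is affine invariant. For constant $f$ it is, up to normalisation, the difference between the entropies of Chow \cite{Chow91} and Firey, which were compared in \cite{GN17}. The second is Firey's entropy, taken with respect to $\mu^*$ instead of $\mu$. We show that both decrease along the flow. The dissipation of $\mathcal J$ bounds the distance from $\mathcal H$ to its least possible value, and it tends to zero on average. No compactness of the normalised bodies is needed, and in general there is none.

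The flag is the analogue of the filtration in \cite{HN75}; for measures on flag manifolds see \cite{KLM09}. Theorem \ref{main2} is modelled on the Bando--Siu picture \cite{BS94,DW04}, in which the Yang--Mills flow on an unstable bundle converges to the sum of its stable factors. See \cite{CHT22} for a related phenomenon for the inverse Monge--Amp\`ere flow. We use no result from these works.

\begin{remark}
Theorem \ref{main1} and Theorem \ref{main2}(i) do not use the logarithmic Brunn--Minkowski inequality. The other statements rely on the preprints \cite{OAI26,LSX26}, through Lemma \ref{logM} only. Some input of this kind is unavoidable, since Theorem \ref{main2}(iii) implies uniqueness up to linear maps for the even logarithmic Minkowski problem. We make no claim about the asymptotics of non-symmetric bodies. When (c) fails, we do not determine the exact size of the error in Theorem \ref{main2}(i), except in the example of Remark \ref{example}.
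\end{remark}

In Section 2 we collect facts from convex geometry, construct the weak solution and prove that $\mathcal H$ is monotone. Section 3 contains the estimates, and Section 4 the proofs of the theorems.

\section{Preliminary}

We refer to \cite{Sch14} for the basic theory of convex bodies. ``Symmetric'' means origin-symmetric, $B$ is the unit ball, and $P_E$ is the orthogonal projection onto $E$. Support functions are extended to $\R^N$ with homogeneity one. For an invertible linear map $A$, let $A_*m$ be the image of $m$ under $x\mapsto Ax/|Ax|$. Then
\[
\V_{AK}=(A^{-T})_*\V_K ,
\]
and $S_K$ and $\V_K$ are weakly continuous in $K$. If $\R^N$ is the orthogonal sum of subspaces $Y_l$ and $K=\prod K_l$ with $K_l\subset Y_l$ symmetric, then
\begin{equation}\label{product}
\V_K=\sum_l\frac{\dim Y_l}{N}\,\V_{K_l}.
\end{equation}
Conversely, if $K$ is symmetric and $\V_K$ is concentrated on $\bigcup Y_l$, then $K$ is such a product. Indeed, a convex body is the intersection of its supporting half-spaces with normals in the support of $S_K$.

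We use the following two theorems, valid in every dimension $d$.

\begin{lem}[\cite{BLYZ13}]\label{BLYZ}
An even probability measure equals $\V_K$ for some symmetric convex body $K$ if and only if it is polystable.
\end{lem}

\begin{lem}[\cite{OAI26,LSX26}]\label{logM}
For symmetric convex bodies $K,L\subset\R^d$,
\begin{equation}\label{logMineq}
\int\log\frac{h_L}{h_K}\,d\V_K\ge\frac1d\log\frac{|L|}{|K|}.
\end{equation}
If equality holds, then $K$ is a direct sum $K_1+\dots+K_a$, $a\ge1$, and $L=c_1K_1+\dots+c_aK_a$ with $c_1,\dots,c_a>0$.
\end{lem}

The inequality is equivalent to the theorem of \cite{OAI26} by \cite{BLYZ12}, and the equality cases are from \cite{LSX26}. If $\V_K=\V_L$, adding \eqref{logMineq} to the same inequality with $K$ and $L$ interchanged shows that equality holds. A nontrivial direct sum never has a stable cone-volume measure. So a stable measure determines its symmetric body up to dilation.

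\begin{lem}\label{HN}
Let $\mu$ be even and not concentrated on a great subsphere. Then the flag $(E_i)$ is well defined and $\lambda_1>\dots>\lambda_r>0$. The measure $\mu^*$ is semistable with $\mu^*(E_i)=\dim E_i/N$, and the measures $m_l$ are stable.
\end{lem}

\begin{proof}
The function $E\mapsto\mu(E)$ is upper semicontinuous on each Grassmannian, so the maximum $\lambda_i$ is attained. Since
\[
\mu(E)+\mu(E')\le\mu(E+E')+\mu(E\cap E'),
\]
the sum of two maximisers is a maximiser. So there is a largest one, and its maximality gives $\lambda_{i+1}<\lambda_i$. Also $\lambda_r>0$ because $\mu(E_{r-1})<1$. We have $\mu(\Sigma_i)=\lambda_id_i$, and for any subspace $E$,
\begin{align*}
\mu(E\cap\Sigma_i)&\le\mu\big((E\cap E_i)+E_{i-1}\big)-\mu(E_{i-1})\\
&\le\lambda_i\big(\dim(E\cap E_i)-\dim(E\cap E_{i-1})\big).
\end{align*}
Dividing by $N\lambda_i$ and summing gives the claims on $\mu^*$. Finally, if $\{0\}\ne Y\subsetneq W_l$, then $\mu^*(H_{l-1}+Y)<(\dim H_{l-1}+\dim Y)/N$ because the chain is maximal. As $m_l=\mu^*_{H_l/H_{l-1}}$, this says that $m_l$ is stable.
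\end{proof}

The next lemma is essentially contained in \cite{BLYZ13}. We recall the argument.

\begin{lem}\label{coercive}
Let $m$ be stable on $\R^d$. Then $\int\log h_K\,dm-\frac1d\log|K|$ is bounded from below on symmetric convex bodies. It tends to $+\infty$ when $|K|=1$ and $\operatorname{diam}K\to\infty$.
\end{lem}

\begin{proof}
It suffices to prove the last statement along a subsequence of any given sequence. Let $a_1\le\dots\le a_d$ be the semi-axes of the John ellipsoid of $K$. Their product is comparable to $1$, and $a_d/a_1\to\infty$. We may assume that their directions converge to an orthonormal basis $e_1,\dots,e_d$. For $0<\eta<d^{-1/2}$, let $U_j$ be the set of unit vectors $x$ for which $j$ is the largest index with $|x\cdot e_j|\ge\eta$. By stability we can fix $\eta$ so that $\theta_j=m(U_1\cup\dots\cup U_j)<j/d$ for all $j<d$. Eventually $h_K\ge\eta a_j/2$ on $U_j$. Summation by parts gives
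\[
\int\log h_K\,dm\ge\frac1d\sum_j\log a_j+\sum_{j<d}\Big(\frac jd-\theta_j\Big)\log\frac{a_{j+1}}{a_j}-C\to\infty.\qedhere
\]
\end{proof}

We turn to the flow. In the next three lemmas no symmetry is assumed.

\begin{lem}\label{compact}
Classical solutions are weak solutions. If $v_j$ are weak solutions with data $(\mu_j,\Omega_0^j)\to(\mu,\Omega_0)$, then a subsequence converges locally uniformly to a weak solution with data $(\mu,\Omega_0)$, and $\Omega_t^j\to\Omega_t$ for $t<T$ along it.
\end{lem}

\begin{proof}
For smooth data the classical solution exists, and stays smooth and uniformly convex, until its volume vanishes \cite{And00}. Put $\omega=-u_t$ and $b_{ij}=\nabla_{ij}u+u\delta_{ij}$, so that $\omega\det b=f$. In the coordinates $(x,t)$ the volume element is $\omega\det b\,dx\,dt$, which gives \eqref{weak}. Concavity is the Harnack inequality of \cite{Chow91,And94}. Indeed, $Z=\omega_t/\omega=-\operatorname{tr}(b^{-1}b_t)$ satisfies
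\[
Z_t=\omega b^{ij}\nabla_{ij}Z+2b^{ij}\nabla_i\omega\nabla_jZ+Z^2+\operatorname{tr}\big((b^{-1}b_t)^2\big),
\]
and the last term is at least $Z^2/n$. Hence $Z\ge-n/(Nt)$, which means that $u(x,\tau^N)$ is concave in $\tau$. So the set $\{(X,\tau):X\in\Omega_{\tau^N}\}$ is convex, and $v^{1/N}$ is concave.

The functions $v_j^{1/N}$ are concave and uniformly bounded. A subsequence converges locally uniformly in $\operatorname{int}\Omega_0$ to a concave function $v^{1/N}$, and the gradients converge almost everywhere. Taking $g=g(t)$ in \eqref{weak}, we see that $v$ pushes the volume forward to Lebesgue measure on $[0,T]$. So the level sets of $v$ are null, and by concavity $Dv\ne0$ almost everywhere. Now \eqref{weak} passes to the limit by dominated convergence. The indicator functions of $\Omega_t^j$ converge almost everywhere to that of $\Omega_t$, and for convex bodies this implies Hausdorff convergence.
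\end{proof}

\begin{lem}\label{unique}
Two weak solutions with the same data coincide.
\end{lem}

\begin{proof}
Let $v,v'$ be the solutions, and let $w=(1+\eps)v'$. The map $\Phi_v=(-Dv/|Dv|,v)$ pushes the volume forward to $\mu\otimes dt$ on $S^n\times[0,T]$. The map $\Phi_w$ pushes it forward to $(1+\eps)^{-1}\mu\otimes dt$ on $S^n\times[0,(1+\eps)T]$. Let $\tilde u(\cdot,t)$ be the support function of $\{w>t\}$, and put
\[
U=\{v>w\},\qquad \Gamma=\{(x,t)\in S^n\times(0,T):u(x,t)>\tilde u(x,t)\}.
\]
If $X\in U$ and $\Phi_w(X)=(x,t)$, then $X$ is an interior point of $\Omega_t$, so $u(x,t)>X\cdot x=\tilde u(x,t)$. If $\Phi_v(X)=(x,t)\in\Gamma$, then $X\cdot x=u(x,t)>\tilde u(x,t)$, so $w(X)<t=v(X)$. Therefore
\[
(1+\eps)|U|\le(\mu\otimes dt)(\Gamma)\le|U|,
\]
and the open set $U$ is empty. Let $\eps\to0$ and interchange $v$ and $v'$.
\end{proof}

For a weak solution, $u(x,\cdot)$ is nonincreasing and is concave in $t^{1/N}$. So the right derivative $\partial_t^+u=-\omega$ exists for $0<t<T$, and $t^{n/N}\omega$ is nondecreasing and right-continuous in $t$.

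\begin{lem}\label{equation}
For every $t\in(0,T)$ we have $\omega\,dS_{\Omega_t}=d\mu$. If all $\Omega_t$ contain the origin, then $(T-t)\,\omega\le(T/t)^{n/N}u$.
\end{lem}

\begin{proof}
For $t<t'<T$ put
\[
\omega_{t'}=\frac{u(\cdot,t)-u(\cdot,t')}{Nt^{n/N}\big(t'^{1/N}-t^{1/N}\big)} .
\]
By concavity, $\omega_{t'}$ decreases to $\omega$ as $t'\downarrow t$. Hence $\omega_{t'}\,dS_{\Omega_t}\ge d\mu$ for classical solutions. By Lemmas \ref{compact} and \ref{unique} every weak solution is a limit of classical ones, and this inequality passes to the limit. Thus $\omega\,dS_{\Omega_t}\ge d\mu$. On the other hand, Minkowski's first inequality gives
\[
\int\big(u(\cdot,t)-u(\cdot,t')\big)\,dS_{\Omega_t}\le N(T-t)^{n/N}\big((T-t)^{1/N}-(T-t')^{1/N}\big).
\]
Dividing by $t'-t$ and letting $t'\downarrow t$, we get $\int\omega\,dS_{\Omega_t}\le1$. So the two measures are equal. For the last claim let $t'\to T$ in $\omega\le\omega_{t'}$, and use $N(T^{1/N}-t^{1/N})\ge T^{-n/N}(T-t)$.
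\end{proof}

From now on $\mu$ is even and not concentrated on a great subsphere, and $\Omega_0$ is symmetric. By uniqueness all $\Omega_t$ are symmetric. After a dilation we may assume $T=1$. We use $s=-\log(1-t)$ as the time variable, and write $\Omega_s$, $\Lambda_s$ and $\V_s=\V_{\Omega_s}$. Thus $|\Omega_s|=e^{-s}$, and $\Lambda_s=e^{\lambda_is}$ on $F_i$. Put $\rho=N(1-t)\omega/u$. By Lemma \ref{equation},
\begin{equation}\label{rho}
\partial_s^+\log u=-\frac\rho N,\qquad d\mu=\rho\,d\V_s,\qquad 0\le\rho\le Nt^{-n/N}.
\end{equation}
In particular $\rho\le2N$ for $s\ge1$. Also $\rho>0$ $\mu$-almost everywhere, and $\rho^{-1}d\mu\le d\V_s$. The entropy $\mathcal H(s)=\int\log\rho\,d\mu$ is nonnegative by Jensen's inequality. It is integrable near $s=0$ by \eqref{rho}, and it is right-continuous because $t^{n/N}\omega$ is monotone and right-continuous.

\begin{lem}\label{monotone}
The functional $\mathcal H$ is nonincreasing.
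\end{lem}

\begin{proof}
Let $0<s<s'$, and let $\bar\rho(x)$ be the mean of $\rho(x,\cdot)$ over $[s,s']$. For $K=\Omega_s$ and $L=\Omega_{s'}$, inequality \eqref{logMineq} says that $\int\bar\rho\,d\V_s\le1$. Hence $\int\bar\rho/\rho(\cdot,s)\,d\mu\le1$. Applying Jensen's inequality twice,
\[
\frac1{s'-s}\int_s^{s'}\mathcal H\le\int\log\bar\rho\,d\mu\le\mathcal H(s).
\]
It follows by differentiation that the left-hand side is nonincreasing in $s$ for fixed $s'$. So the primitive of $\mathcal H$ is concave, and its right derivative $\mathcal H$ is nonincreasing.
\end{proof}

\section{A priori estimates}

Put $\lambda_{r+1}=0$, and define $q=\rho/(N\lambda_i)$ on $\Sigma_i$. We introduce
\begin{gather*}
G_i(s)=\int_{\Sigma_i}(\log u+\lambda_is)\,d\mu,\qquad D_i(s)=\int_{\Sigma_i}(q+q^{-1}-2)\,d\mu,\\
\delta_i(s)=\frac{\dim E_i}N-\int_{E_i}\frac{d\mu}\rho,\qquad \Delta(s)=N\sum_{i=1}^r(\lambda_i-\lambda_{i+1})\,\delta_i(s).
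\end{gather*}
Clearly $D_i\ge0$ and $\delta_0=0$. Since $\V_s$ is semistable by Lemma \ref{BLYZ}, and $\rho^{-1}d\mu\le d\V_s$, we also have $\delta_i\ge0$. The functional $\mathcal J$ in \eqref{functionals} equals $\sum_iG_i/(N\lambda_i)$.

\begin{lem}\label{dissipation}
For almost every $s$,
\begin{align}
G_i'&=-\lambda_iD_i-N\lambda_i^2(\delta_i-\delta_{i-1}),\label{Gi}\\
-N\mathcal J'&=\int(q-1)\,d\mu=\sum_iD_i+\Delta .\label{J}
\end{align}
Moreover $\mathcal J(s)=o(s)$ as $s\to\infty$.
\end{lem}

\begin{proof}
By \eqref{rho}, $G_i'=-\lambda_i\int_{\Sigma_i}(q-1)\,d\mu$. Since $\mu(\Sigma_i)=\lambda_id_i$,
\begin{equation}\label{qinv}
\int_{\Sigma_i}(q^{-1}-1)\,d\mu=N\lambda_i(\delta_{i-1}-\delta_i).
\end{equation}
Now \eqref{Gi} follows from $q-1=(q+q^{-1}-2)-(q^{-1}-1)$, and \eqref{J} follows by summation. In particular $\mathcal J$ is nonincreasing.

Let $\sigma$ be the uniform probability measure on $S^n$. For $0<\eps<1$ the measure $(1-\eps)\mu^*+\eps\sigma$ is stable. As $u$ is bounded from above, Lemma \ref{coercive} gives
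\[
(1-\eps)\int\log u\,d\mu^*\ge-\frac sN-C_\eps .
\]
Letting $s\to\infty$ and then $\eps\to0$, we get $\liminf\mathcal J(s)/s\ge0$.
\end{proof}

\begin{lem}\label{TV}
As $s\to\infty$, $\mathcal H(s)$ decreases to $\mathcal H^*=\sum_i\lambda_id_i\log(N\lambda_i)$, and $\V_s\to\mu^*$ in total variation.
\end{lem}

\begin{proof}
We have $\mathcal H-\mathcal H^*=\int\log q\,d\mu\le\int(q-1)\,d\mu$. By Lemmas \ref{monotone} and \ref{dissipation},
\[
\mathcal H(s)-\mathcal H^*\le\frac1s\int_0^s(\mathcal H-\mathcal H^*)\le\frac Ns\big(\mathcal J(0)-\mathcal J(s)\big)\to0 .
\]
On the other hand, \eqref{qinv} gives $\int q^{-1}d\mu=1-\Delta$. So
\[
\mathcal H-\mathcal H^*=\int(\log q+q^{-1}-1)\,d\mu+\Delta ,
\]
and both terms on the right are nonnegative. Hence $q^{-1}\to1$ in $\mu$-measure and $\int q^{-1}d\mu\to1$, which implies $q^{-1}\to1$ in $L^1(\mu)$. Finally $d\V_s\ge\rho^{-1}d\mu=q^{-1}d\mu^*$, and $\V_s$ and $\mu^*$ are probability measures.
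\end{proof}

The next lemma turns convergence in measure into a $C^0$ estimate.

\begin{lem}\label{C0}
Let $\kappa_1>\dots>\kappa_r$ and $s_j\to\infty$. Let $K_j$ be symmetric bodies such that $s_j^{-1}\log h_{K_j}\to-\kappa_i$ in $\mu$-measure on each $\Sigma_i$, and
\[
\liminf s_j^{-1}\log|K_j|\ge-\sum_id_i\kappa_i .
\]
If $M_j$ is the linear map equal to $e^{\kappa_is_j}$ on $F_i$, then
\[
e^{-o(s_j)}B\subset M_jK_j\subset e^{o(s_j)}B .
\]
In particular $s_j^{-1}\log h_{K_j}(x)\to-\kappa_i$ for every $x\in\Sigma_i$.
\end{lem}

\begin{proof}
Since $\mu^*$ is semistable and $\mu^*(E_i)=\dim E_i/N$, the support of $\mu|_{E_i}$ contains a basis of $E_i$. Fix small neighbourhoods in $E_i\cap S^n$ of the basis vectors, and let $\eps>0$. For large $j$, each neighbourhood contains a point where $h_{K_j}\le e^{-(\kappa_i-\eps)s_j}$. These points form a uniformly nondegenerate basis of $E_i$. As $h_{K_j}$ is a norm, $h_{K_j}\le Ce^{-(\kappa_i-\eps)s_j}$ on all of $E_i\cap S^n$. Hence $M_jK_j\subset e^{o(s_j)}B$. The symmetric body $M_jK_j$ has volume at least $e^{-o(s_j)}$, and the other inclusion follows. The last claim follows from $h_{K_j}(x)=h_{M_jK_j}(M_j^{-1}x)$.
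\end{proof}

We also need a version of the subspace concentration inequality for neighbourhoods of a subspace.

\begin{lem}\label{near}
Let $K$ be symmetric, let $E\ne\{0\}$ be a subspace, and let $0<\eps\le1/6$. Suppose $h_K(x-P_Ex)\le\eps h_K(x)$ on a Borel set $U\subset S^n$. Then $\V_K(U)\le\dim E/N+C\eps$, where $C$ is an absolute constant.
\end{lem}

\begin{proof}
Let $L=K\cap P_E^{-1}(\frac12P_EK)$. By Brunn's theorem, the fibre of $K$ over $y/2$ has at least the volume of the fibre over $y\in E$. So $|L|\ge2^{-\dim E}|K|$. We have $h_L\le h_K$ everywhere, and on $U$
\[
h_L(x)\le\tfrac12h_K(P_Ex)+h_K(x-P_Ex)\le\tfrac{1+3\eps}2\,h_K(x).
\]
Hence \eqref{logMineq} gives $\V_K(U)\log\frac2{1+3\eps}\le\frac{\dim E}N\log2$.
\end{proof}

Finally we show that the limit of the cone-volume measures determines the affine shape, even when the bodies degenerate. The argument in Step 2 below is due to Furstenberg \cite{Fur63}.

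\begin{proposition}\label{shape}
Let $K_j$ be symmetric bodies with $\V_{K_j}\to\mu^*$ in total variation. Then there are $A_j\in GL(N)$ with $A_jK_j\to Q_\mu$.
\end{proposition}

\begin{proof}
We must show that the Banach--Mazur distance from $K_j$ to $Q_\mu$ tends to zero, so we may pass to subsequences. By John's theorem choose $A_j$ with $B\subset A_jK_j\subset\sqrt NB$. Composing $A_j$ with an orthogonal map, we may assume that $R_j=A_j^{-T}$ preserves every $H_l$. Let $A_jK_j\to K$ and $m=\V_K$. Linear maps preserve total variation, so $(R_j)_*\mu^*\to m$ weakly.

Step 1: the quotient measures converge. Since $H_l$ is closed, $m(H_l)\ge\mu^*(H_l)=\dim H_l/N$. Since $m$ is semistable, equality holds. Any weak limit of $(R_j)_*(\mu^*|_{H_l})$ is carried by $H_l$, is at most $m$, and has mass $m(H_l)$. So it is $m|_{H_l}$. Subtracting the same statement for $l-1$, we obtain
\[
(R_j)_*\big(\mu^*|_{H_l\setminus H_{l-1}}\big)\to m|_{H_l\setminus H_{l-1}} .
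\]
The limit does not charge $H_{l-1}$, so we may project to the sphere of $W_l$. With $R_j^l=P_{W_l}R_j|_{W_l}$ this gives
\[
(R_j^l)_*m_l\to\tilde m_l:=m_{H_l/H_{l-1}} .
\]
The measure $\tilde m_l$ is semistable, because $m$ is semistable with equality on $H_{l-1}$ and $H_l$.

Step 2: the maps $R_j^l$ do not degenerate. Let $R_j^l/\|R_j^l\|\to R^l\ne0$, and suppose that $Y=\ker R^l\ne\{0\}$. For $x\notin Y$ the direction of $R_j^lx$ converges to that of $R^lx$. Since $m_l$ is stable,
\[
\tilde m_l(\operatorname{im}R^l)\ge1-m_l(Y)>\frac{\dim\operatorname{im}R^l}{\dim W_l},
\]
which contradicts Step 1. So $R^l$ is invertible, and $\tilde m_l=(R^l)_*m_l$.

Step 3: the limit splits. By Lemma \ref{BLYZ}, $H_{l-1}$ has a complement $H_{l-1}'$ which carries all the mass of $m$ outside $H_{l-1}$. Then $W_l'=H_l\cap H_{l-1}'$ is a complement of $H_{l-1}$ in $H_l$, and it carries $m|_{H_l\setminus H_{l-1}}$. Let $R$ be the linear map equal to $(R^l)^{-1}P_{W_l}$ on each $W_l'$. It is invertible, and
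\[
\V_{R^{-T}K}=R_*m=\sum_l\frac{\dim W_l}N\,m_l .
\]
By \eqref{product} and uniqueness for stable measures, $R^{-T}K$ is a product of dilates of the bodies $Q_l$. Hence $K$ is a linear image of $Q_\mu$.
\end{proof}

\section{Proof of Theorems \ref{main1}--\ref{main3} and \ref{main4}}

\begin{proof}[Proof of Theorem \ref{main1}]
Approximate $\mu$ by smooth positive densities and $\Omega_0$ by smooth uniformly convex bodies. Lemma \ref{compact} gives a weak solution, and Lemma \ref{unique} shows that it is unique. The two lemmas together give continuous dependence. The equation is Lemma \ref{equation}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By Lemma \ref{dissipation}, the mean of $\sum D_i$ over $[0,s]$ tends to $0$, and the mean of $\int q\,d\mu$ tends to $1$. The Cauchy--Schwarz inequality and the identity $(q-1)^2=q(q+q^{-1}-2)$ then show that the mean of $\int|q-1|\,d\mu$ tends to $0$. On $\Sigma_i$ we have
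\[
\log u(\cdot,s)+\lambda_is=\log u(\cdot,0)-\lambda_i\int_0^s(q-1).
\]
So $s^{-1}\log u\to-\lambda_i$ in $L^1(\Sigma_i,\mu)$. Since $\sum\lambda_id_i=1$, Lemma \ref{C0} applies with $\kappa_i=\lambda_i$ and gives
\begin{equation}\label{subexp}
e^{-o(s)}B\subset\Lambda_s\Omega_s\subset e^{o(s)}B .
\end{equation}
This proves (i). As $\lambda_r>0$, it also shows that $\Omega_s$ shrinks to the origin. Part (ii) is Lemma \ref{TV}, and (iii) follows from (ii) and Proposition \ref{shape}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Let $\widehat\Omega_s=\Lambda_s\Omega_s$, with support function $\hat u$. Its volume is $1$. For $x\in\Sigma_i$ write $\bar x=P_{F_i}x$, so that $|\bar x|=\dist(x,E_{i-1})$. There is $c>0$, depending only on the slopes, such that
\begin{equation}\label{uhat}
e^{\lambda_is}u(x,s)=\hat u(\bar x+y,s),\qquad y\in E_{i-1},\quad|y|\le e^{-2cs},
\end{equation}
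where $\bar x+y=e^{\lambda_is}\Lambda_s^{-1}x$ and $|\bar x|\le|\bar x+y|\le1$. In particular the direction of $\Lambda_s^{-1}x$ converges to that of $\bar x$. By Lemma \ref{TV},
\begin{equation}\label{graded}
\V_{\widehat\Omega_s}=(\Lambda_s^{-1})_*\V_s\to\sum_i\frac{d_i}N\,\mu_i\qquad\text{weakly}.
\end{equation}
By \eqref{product}, every subsequential limit of $\widehat\Omega_s$ is therefore a product $L_1\times\dots\times L_r$ with $\V_{L_i}=\mu_i$. Clearly (a) implies (b).

\emph{(b) implies (c).} The bodies $\widehat\Omega_s$ have a subsequential limit, so each $\mu_i$ is polystable by Lemma \ref{BLYZ}. Also $C^{-1}\le\hat u\le C$ on $S^n$. We prove \eqref{logmoment} by induction, the case $i=1$ being trivial. Suppose that it holds for the indices $1,\dots,i$, where $i<r$. Then $G_1,\dots,G_i$ are bounded from below by \eqref{uhat}. By \eqref{Gi},
\[
\frac d{ds}\sum_{j\le i}\frac{G_j}{N\lambda_j^2}\le-\delta_i ,
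\]
so $\delta_i$ is integrable on $(0,\infty)$. Put $a=\lambda_1+1$ and
\[
U_s=\{x\in S^n:\dist(x,E_i)\le e^{-as}\}.
\]
Since $C^{-1}e^{-\lambda_1s}\le u\le C$ on $S^n$, Lemma \ref{near} applies to $\Omega_s$, $E_i$ and $U_s$ with $\eps=Ce^{-s}$ when $s$ is large. Using $\rho\le2N$, we get
\[
\frac{\mu(U_s\setminus E_i)}{2N}\le\int_{U_s\setminus E_i}\frac{d\mu}\rho\le\V_s(U_s)-\int_{E_i}\frac{d\mu}\rho\le\delta_i(s)+Ce^{-s}.
\]
Integration in $s$ shows that $\int_{S^n\setminus E_i}|\log\dist(x,E_i)|\,d\mu<\infty$. This gives \eqref{logmoment} for $i+1$.

\emph{(c) implies (a).} By induction on the dimension, a polystable measure is carried by the summands of a direct sum decomposition, and its normalised restriction to each summand is stable. The definition \eqref{weak} is preserved when $(\Omega_t,\mu)$ is replaced by $(A\Omega_t,(A^{-T})_*\mu)$ with $\det A=1$. If $A$ preserves each $F_i$, then (a) and (c) are unaffected. So we may assume that each $F_i$ is an orthogonal sum of subspaces $W_l$, $l\in I_i$, and that
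\[
\mu_i=\sum_{l\in I_i}\frac{\dim W_l}{d_i}\,m_l ,
\]
with $m_l$ stable on $W_l$. For $l\in I_i$ put
\[
\Sigma_l'=\{x\in\Sigma_i:\bar x\in W_l\},\qquad g_l(s)=\int_{\Sigma_l'}(\log u+\lambda_is)\,d\mu .
\]
Then $\mu(\Sigma_l')=\lambda_i\dim W_l$ and $G_i=\sum_{l\in I_i}g_l$.

Step 1: we claim that
\begin{equation}\label{gl}
g_l(s)=\lambda_i\dim W_l\int\log\hat u\,dm_l+\int_{\Sigma_l'}\log|\bar x|\,d\mu+o(1).
\end{equation}
By \eqref{uhat} the error is the integral over $\Sigma_l'$ of $\log\big(\hat u(\bar x+y)/\hat u(\bar x)\big)$. Where $|\bar x|\ge e^{-cs}$, \eqref{subexp} gives $\hat u(y)\le e^{o(s)-cs}\hat u(\bar x)$, so the integrand tends to zero uniformly. Where $|\bar x|<e^{-cs}$, its absolute value is at most
\[
o(s)+\big|\log|\bar x|\big|\le C\big|\log|\bar x|\big| .
\]
By \eqref{logmoment} the integral over this set tends to zero. This proves \eqref{gl}.

Step 2: each $g_l$ converges. Let $K_{l,s}=P_{W_l}\widehat\Omega_s$. By Lemma \ref{coercive},
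\begin{equation}\label{projections}
\dim W_l\int\log\hat u\,dm_l\ge\log|K_{l,s}|-C,\qquad\prod_l|K_{l,s}|\ge|\widehat\Omega_s|=1 .
\end{equation}
Together with \eqref{gl}, this shows that $\mathcal J$ is bounded from below. By \eqref{J}, all $D_i$ and all $\delta_i$ are integrable on $(0,\infty)$. For $l\in I_i$ put
\[
\gamma_l=\int_{\Sigma_l'}\frac{d\mu}\rho-\frac{\dim W_l}N .
\]
The semistability of $\V_s$, applied to $E_{i-1}+W_l$, gives $\gamma_l\le\delta_{i-1}$. Also $\sum_{l\in I_i}\gamma_l=\delta_{i-1}-\delta_i$. Hence $|\gamma_l|\le N(\delta_{i-1}+\delta_i)$. As in Lemma \ref{dissipation},
\[
g_l'=-\lambda_i\int_{\Sigma_l'}(q+q^{-1}-2)\,d\mu+N\lambda_i^2\gamma_l .
\]
The right-hand side is integrable. So $g_l$ converges, and by \eqref{gl} the integral $\int\log\hat u\,dm_l$ has a finite limit $\beta_l$.

Step 3: convergence of the bodies. By \eqref{projections} the volumes $|K_{l,s}|$ are bounded from above, and hence also from below. By Lemma \ref{coercive} the bodies $K_{l,s}$ are bounded, and so is $\widehat\Omega_s$. By \eqref{graded} and \eqref{product}, any subsequential limit is a product of bodies $K_l\subset W_l$ with $\V_{K_l}=m_l$. This determines $K_l$ up to dilation, and the condition $\int\log h_{K_l}\,dm_l=\beta_l$ fixes the dilation. So the limit is unique, and (a) follows.
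\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $r\ge2$, then $\mu$ is not semistable and $\lambda_r<1/N$. The normalised bodies are then unbounded by Theorem \ref{main2}(i). If $r=1$, then $\Lambda_t=(T-t)^{-1/N}I$ and $\mu_1=\mu$. Condition \eqref{logmoment} is trivial, and Theorem \ref{main3} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main4}]
Write $h=h_{K_p}$. The normalisation gives $d\V_{K_p}=h^pd\mu$. If $R$ is the circumradius of $K_p$, then $h(x)\ge R|x\cdot e|$ for some unit vector $e$. So $R^p\int|x\cdot e|\,d\mu\le1$, and $h^p\le C$ uniformly in $p$.

Let $L$ be the centred ellipsoid whose semi-axes in $F_i$ equal $(N\lambda_i)^{-1/p}$. Then $h_L^p\le(N\lambda_i)^{-1}$ on $\Sigma_i$, and so $\int h_L^p\,d\mu\le1$. By \eqref{logMineq} and Jensen's inequality,
\[
\frac pN\log\frac{|L|}{|K_p|}\le\log\int\frac{h_L^p}{h^p}\,d\V_{K_p}\le0 .
\]
Therefore
\begin{equation}\label{volp}
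p\log|K_p|\ge-\sum_id_i\log(N\lambda_i)+O(p).
\end{equation}
Lemma \ref{coercive} for the measure $(1-\eps)\mu^*+\eps\sigma$ gives
\[
(1-\eps)\int\log h^p\,d\mu^*+C\eps\ge\frac pN\log|K_p|-pC_\eps .
\]
Put $z=N\lambda_ih^p$ on $\Sigma_i$, so that $d\V_{K_p}=z\,d\mu^*$. Letting $p\to0$ and then $\eps\to0$, we obtain $\liminf\int\log z\,d\mu^*\ge0$. Since $\int z\,d\mu^*=1$, it follows that $\int(z-1-\log z)\,d\mu^*\to0$. Hence $z\to1$ in $L^1(\mu^*)$, that is, $\V_{K_p}\to\mu^*$ in total variation. Proposition \ref{shape} gives the maps $A_p$. The pointwise convergence of $h^p$ follows from \eqref{volp} and Lemma \ref{C0}, with $s=1/p$ and $\kappa_i=\log(N\lambda_i)$.
\end{proof}

\begin{remark}\label{example}
If $\omega(x,t)=0$, then $u(x,t)=u(x,0)$, because $t^{n/N}\omega$ is nondecreasing. By Lemma \ref{equation}, $\Omega_t$ is therefore cut out of $\Omega_0$ by half-spaces with normals in the support of $\mu$. So for finitely supported $\mu$ the weak solution is the crystalline flow.

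The stable, strictly semistable and unstable cases can all be seen for hexagons. Let $N=2$ and $0<\theta<1$. Let $\mu$ give mass $\theta/2$ to each of $\pm e_1$, and mass $(1-\theta)/4$ to each of $(\pm e_1\pm e_2)/\sqrt2$. The bodies
\[
\{|X_1|\le a,\ |X_1|+|X_2|\le b\},\qquad b>a,
\]
evolve by $4(b-a)\dot a=-\theta$ and $4a\dot b=-(1-\theta)$. Thus $\zeta=b/a$ satisfies
\[
\theta\,\frac{d\zeta}{d\log a}=(1-2\theta)\zeta-(1-\theta).
\]
For $\theta<1/2$ the measure is stable, and $\zeta\to(1-\theta)/(1-2\theta)$. For $\theta>1/2$ the widths $a$ and $b$ are comparable to $(T-t)^\theta$ and $(T-t)^{1-\theta}$. For $\theta=1/2$ the measure is semistable but not polystable, and $\zeta\sim\frac12|\log(T-t)|$. In the last two cases the affine limit shape $Q_\mu$ is a square.
\end{remark}

\end{document}
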